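\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,shuffle,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathcal{S}_p}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Radius of Convergence of the Logarithmic Signature and the
Lyons--Sidorova Conjecture for Rough Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The signature of a rough path decays factorially, but its logarithm usually
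has a finite radius of convergence. Lyons and Sidorova conjectured that
straight lines are the only exceptions among paths of bounded variation.
Boedihardjo, Geng and Wang corrected the statement to allow conjugation, and
Boguslavskaya recently proved it for paths of bounded variation in finite
dimensions.

We solve the problem for weakly geometric $p$-rough paths in any Banach
space, for every $p\geqslant1$, and we determine the radius when it is
finite. The radius is infinite if and only if the signature is conjugate to
the exponential of a Lie polynomial of degree at most $p$. Every other
signature is a power of a unique indivisible signature $h$, and the radius
then equals the infimum over $c>0$ of the radii of convergence of
$(c+h)^{-1}$. In particular it is at most $\pi/\|v\|$, where $v$ is the
increment of $h$, and the constant $\pi$ is optimal. We also answer the
question of Boedihardjo, Geng and Wang on rough paths whose logarithmic
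signature is entire over every time interval.

The proof turns a single spectral resonance of the logarithmic signature into
a family of vanishing rough integrals. It then shows that these cannot all
vanish along the axis of an indivisible signature.
\end{abstract}

\tableofcontents

\section{Introduction}

A continuous path $\gamma:[0,1]\to V$ of bounded variation (BV) in a Banach
space determines the tensor series
\[
S(\gamma)=\sum_{n=0}^\infty\int_{0<t_1<\cdots<t_n<1}
d\gamma_{t_1}\otimes\cdots\otimes d\gamma_{t_n},
\]
called its \emph{signature}. Rough path theory \cite{Lyo98} extends the
construction to $p$-rough paths for every $p\geqslant1$. The signature turns
concatenation into multiplication, and it identifies a path up to tree-like
pieces \cite{HL10,BGLY16}. By a theorem of Chen \cite{Che57}, its logarithm
is a Lie series.

For a tensor series $a=(a_n)$, let $R(a)$ be the radius of convergence
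(R.O.C.) of $\sum\|a_n\|z^n$. Factorial decay gives $R(S(\gamma))=\infty$.
The logarithm has positive R.O.C.\ \cite{LS06,CL16}, but typically a finite
one. Since $\log S(\gamma)$ is the universal form of the Magnus expansion,
this radius measures how large the coefficients of a linear equation driven
by $\gamma$ can be before the expansion of its solution may diverge.

\subsection{Motivation: the conjecture of Lyons and Sidorova}

A line segment with increment $v$ has logarithmic signature $v$. Lyons and
Sidorova \cite{LS06} conjectured that no other tree-reduced BV path has a
logarithmic signature with infinite R.O.C. They proved this for two classes
of paths, by finding developments into Lie groups whose endpoints have no
logarithm. Friz, Lyons and Seigal \cite{FLS24} treated BV paths whose
logarithmic signature is a polynomial.

Boedihardjo, Geng and Wang \cite{BGW25} pointed out that infinite R.O.C.\ is
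preserved by conjugation, so the conclusion should read ``conjugate to a line
segment''. For non-closed paths they derived a system of integral identities
from the poles of the Baker--Campbell--Hausdorff series. They deduced that a
BV path lies on a line if its logarithmic signature has infinite R.O.C.\ over
\emph{every} time interval. They asked for the rough path version of this
theorem, and for a treatment of loops.

The strongest result known to us is due to Boguslavskaya \cite{Bog26}, who
proved the modified conjecture for BV paths in finite-dimensional spaces. Her
proof combines matrix isospectrality, resonant developments, the metric tree
of rectifiable signatures and Fourier inversion of Stieltjes measures. It
does not cover rough paths or infinite-dimensional spaces, and it concerns
only whether the radius is infinite. For rough paths the answer has to be
different. The \emph{pure rough paths} $t\mapsto e^{tl}$ of \cite{BGS20},
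with $l$ a Lie polynomial, are further exceptions, and some of them are
loops.

\subsection{Summary of main results and novelty}

\emph{Main results.} Let $V$ be any real Banach space, let $p\geqslant1$, and
let $\X$ be a weakly geometric $p$-rough path over $V$.

\medskip\noindent(A) \emph{The logarithmic signature of $\X$ has infinite
R.O.C.\ if and only if the tree-reduction of $\X$ is conjugate to a pure
rough path of degree at most $p$} (Theorem \ref{thm:class}). For $p=1$ and
$\dim V<\infty$ this is the theorem of \cite{Bog26}.

\medskip\noindent(B) In all other cases $S(\X)=h^q$ for a unique signature
$h$ which is not a proper power, and \emph{the radius is given exactly by}
\begin{equation}\label{eq:formula}
R(\log S(\X))=\inf_{c>0}R\big((c+h)^{-1}\big)
\end{equation}
(Theorem \ref{thm:radius}).

\medskip\noindent(C) Consequently there is a gap between the two cases. If
$h$ has increment $v\neq0$, then $R(\log S(\X))\leqslant\pi/\|v\|$, and $\pi$
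is optimal. For loops there is a similar bound in terms of the first nonzero
level of $\log h$. Both (B) and (C) appear to be new already for piecewise
linear paths in the plane.

\medskip\noindent(D) \emph{The logarithmic signature has infinite R.O.C.\
over every time interval if and only if $\X$ is a time change of a pure rough
path} (Theorem \ref{thm:local}). This answers the first question in
\cite[Section 1.3]{BGW25}.

\medskip\noindent\emph{Novelty.} The inequality $\geqslant$ in
\eqref{eq:formula} is the known resolvent criterion for convergence of the
Magnus expansion \cite{MP70,Lak17}; see \cite{Cas07} for related spectral
criteria. Our contribution is the converse: for an indivisible signature,
convergence cannot survive the first resonance.

The principle that a resonance forces a path integral to vanish comes from
\cite{BGW25}. Resonances and axes in the signature tree are both used in
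\cite{Bog26}. We work with eigenvectors in a Banach algebra of tensor series
in place of explicit matrices. This allows one resonance to be combined with
every polynomial that is invariant under the flow of the logarithmic
signature, at no cost in the radius. We then prove that such polynomials
approximate all polynomials locally along the path. The localisation by
one-forms in that step follows \cite{LQ13,BGLY16}.

\subsection{Further questions}

Two points are not settled here.
\begin{enumerate}
\item For loops, the best constant in \eqref{eq:bounds} below lies between
$\pi$ and $4$. We have not determined it.
\item For the projective norm, \eqref{eq:formula} is an infimum over
developments into Banach algebras (Remark \ref{rem:dev}). We do not know
whether matrix developments give the same infimum.
\end{enumerate}

\section{The logarithmic signature transform}

This section fixes the setting, states the two main theorems, and collects
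the algebraic and analytic tools used in their proofs.

\subsection{Definitions and basic properties}

Let $V$ be a real Banach space. We complete its tensor powers $V^{\otimes n}$
under norms which satisfy
\begin{equation}\label{eq:norms}
\|a\otimes b\|\leqslant\|a\|\|b\|,\qquad \|P_\sigma a\|=\|a\|,\qquad
\|\varphi\otimes\psi\|\leqslant\|\varphi\|\|\psi\|
\end{equation}
for all tensors $a,b$, permutations $\sigma$ of the factors, and bounded
linear functionals $\varphi,\psi$ on tensor powers. The projective, injective
and Hilbert--Schmidt norms are examples. By the Hahn--Banach theorem,
\eqref{eq:norms} implies $\|a\otimes b\|=\|a\|\|b\|$.

Give $T((V))=\prod_{n\geqslant0}V^{\otimes n}$ the product topology and write
its multiplication as $ab$. We write $a_n$ or $\pi_n(a)$ for the $n$-th
component and $\pi^{(n)}$ for truncation at level $n$. A \emph{Lie series}
has its $n$-th component in the closed span of the Lie monomials of degree
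$n$. It is a \emph{Lie polynomial} if only finitely many components are
nonzero. The exponentials of Lie series form a group $G$.

If $L\ne0$ is a Lie series with lowest nonzero component $L_m$, we fix
$\theta=\theta_L\in(V^{\otimes m})^*$ with $\theta(L_m)=1$ and
$\|\theta\|=1/\|L_m\|$, and we put $\theta(a)=\theta(a_m)$. Then
\begin{equation}\label{eq:theta}
\theta(e^{uL}x)=\theta(xe^{uL})=\theta(x)+u\qquad(x\in G,\ u\in\R).
\end{equation}
In particular, the cosets of $e^{\R L}$ are closed.

We identify a weakly geometric $p$-rough path $\X$ on $[0,1]$ with its
\emph{signature path} $t\mapsto X_t\in G$, and we put $X_{s,t}=X_s^{-1}X_t$.
Thus $X_0=\one$ and $S(\X)=X_1$. By Lyons' extension theorem (\cite{Lyo98};
see \cite[Proposition 2.1]{BGLY16}), a reparametrisation achieves
\begin{equation}\label{eq:decay}
\|\pi_n(X_{s,t})\|\leqslant\frac{C^n(t-s)^{n/p}}{\Gamma(1+n/p)}
\qquad(n\geqslant1,\ s<t).
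\end{equation}
The signatures of these paths form a group $\Sp$. If $l$ is a Lie polynomial
of degree at most $p$, then $t\mapsto e^{tl}$ is such a path, called
\emph{pure}. We use $\sqcup$ for concatenation and $\overleftarrow{\Y}$ for
reversal.

A \emph{$p$-path} is a left translate of a signature path by an element of
$\Sp$, on any compact interval. An \emph{arc} is an injective $p$-path. We
use the following result of Boedihardjo, Geng, Lyons and Yang.

\begin{thm}[{\cite[Lemmas 3.2 and 4.6]{BGLY16}}]\label{thm:tree}
Any two distinct points $x,y\in\Sp$ are joined by an arc, which is unique up
to reparametrisation. Its image $[x,y]$ is contained in the image of every
$p$-path from $x$ to $y$.
\end{thm}

The arc from $\one$ to $g$ is the \emph{reduced path} of $g$. A rough path is
\emph{tree-reduced} if its signature path is an arc or is constant, up to
pauses.

For $r>0$, let $A_r$ be the complexification of the real Banach algebra
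\[
\Big\{a\in T((V)):\|a\|_r=\sum_{n}r^n\|a_n\|<\infty\Big\}.
\]
Then $R(a)>r$ implies $a\in A_r$, and $a\in A_r$ implies $R(a)\geqslant r$.
By \eqref{eq:decay}, $\Sp\subseteq A_r$ for every $r$. Hence
\begin{equation}\label{eq:conj}
R(aba^{-1})=R(b)\qquad(a\in\Sp,\ b\in T((V))),
\end{equation}
a quantitative form of \cite[Proposition 2.6]{BGW25}.

\subsection{The Lyons--Sidorova conjecture for rough paths}

\begin{thm}\label{thm:class}
Let $p\geqslant1$ and let $\X$ be a weakly geometric $p$-rough path over $V$.
Then $R(\log S(\X))=\infty$ if and only if
\begin{equation}\label{eq:pure}
S(\X)=a\,e^{l}a^{-1}
\end{equation}
for some $a\in\Sp$ and some Lie polynomial $l$ of degree at most $p$. If $\X$
is tree-reduced, this holds if and only if $\X$ is a reparametrisation of
$\Y\sqcup(e^{tl})_{0\leqslant t\leqslant1}\sqcup\overleftarrow{\Y}$ for such
an $l$ and an initial part $\Y$ of $\X$.
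\end{thm}

For $p<2$ the polynomial $l$ is a vector and the middle piece is a line
segment. Call $h\in\Sp$ \emph{indivisible} if it is not a $j$-th power in
$\Sp$ for any $j\geqslant2$.

\begin{thm}\label{thm:radius}
Suppose that $g\in\Sp$ is not of the form \eqref{eq:pure}. Then $g=h^q$ for a
unique indivisible $h\in\Sp$ and a unique integer $q\geqslant1$, and
\[
R(\log g)=\inf_{c>0}R\big((c+h)^{-1}\big).
\]
If $L_m$ is the lowest nonzero component of $L=\log h$, then
\begin{equation}\label{eq:bounds}
R(\log g)^m\,\|L_m\|\leqslant
\begin{cases}\pi,&m=1,\\ 4,&m\geqslant2.\end{cases}
\end{equation}
The constant $\pi$ is optimal whenever $\dim V\geqslant2$.
\end{thm}

Passing to $h$ is necessary. Running through a path $q$ times multiplies its
logarithmic signature by $q$ and does not change the radius. The proofs have
three steps.
\begin{enumerate}
\item After conjugation, the reduced path of $h$ projects to a simple closed
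curve in the coset space $e^{\R L}\backslash G$ (Section \ref{sec:axis}).
\item If $r<R(L)$ and $h$ has a negative spectral value in $A_r$, then there
is a function $f$ along the path, with $f(0)=1$, such that
$\int f\varphi\,d\psi=0$ for all polynomials $\varphi,\psi$ on that coset
space (Section \ref{sec:res}).
\item No such $f$ exists over a simple closed curve (Section
\ref{sec:nonvan}).
\end{enumerate}

\subsection{Functionals of the signature}

Let $\cE_r$ be the dual of $A_r$. It consists of the sequences $\xi=(\xi_n)$
of bounded real-linear maps $\xi_n:V^{\otimes n}\to\C$ with
$\sup_nr^{-n}\|\xi_n\|<\infty$. Put $\cE=\bigcup_r\cE_r$. Let $\cP$ be the
space of \emph{polynomials}, that is, real functionals with finitely many
nonzero components, and put $\epsilon(a)=a_0$. The truncations of
$\xi\in\cE_r$ converge to $\xi$ in $\cE_{r'}$ for every $r'>r$.

For a word $w=v_1\cdots v_n$ of vectors and $I\subseteq\{1,\dots,n\}$, let
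$v_I$ be the corresponding subword. Put $w^\dagger=(-1)^nv_n\cdots v_1$ and
$\xi^\dagger(a)=\xi(a^\dagger)$. Define the shuffle, half-shuffle and
concatenation products by
\begin{gather*}
(\alpha\shuffle\beta)(w)=\sum_{I}\alpha(v_I)\beta(v_{I^c}),\qquad
(\alpha\succ\beta)(w)=\sum_{I\not\ni n}\alpha(v_I)\beta(v_{I^c}),\\
(\alpha*\beta)(w)=\sum_{k=0}^n\alpha(v_1\cdots v_k)\beta(v_{k+1}\cdots v_n),
\end{gather*}
with the convention $(\alpha\succ\beta)(\one)=0$. Counting terms and using
\eqref{eq:norms} gives the following bounds.

\medskip\noindent\textbf{(E)} The products $\shuffle$ and $\succ$ are bounded
from $\cE_r\times\cE_r$ to $\cE_{2r}$. For every $r'>r$, the product $*$ is
bounded from $\cE_r\times\cE_r$ to $\cE_{r'}$. For fixed $\varphi\in\cP$, the
maps $\alpha\mapsto\alpha\shuffle\varphi$ and
$\alpha\mapsto\alpha\succ\varphi$ are bounded from $\cE_r$ to $\cE_{r'}$.

\medskip
The definitions also give
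\begin{equation}\label{eq:zinbiel}
\gamma\succ(\alpha\succ\beta)=(\gamma\shuffle\alpha)\succ\beta .
\end{equation}
The coproduct $\Delta w=\sum_Iv_I\boxtimes v_{I^c}$ is multiplicative. Here
$\boxtimes$ is a second tensor sign, and
$V^{\otimes j}\boxtimes V^{\otimes k}$ is identified with
$V^{\otimes(j+k)}$. One has $\Delta L=L\boxtimes\one+\one\boxtimes L$ for Lie
series, and $\Delta x=x\boxtimes x$, $x^\dagger=x^{-1}$ for $x\in G$
\cite{Reu93}. Write $(\tau_b\alpha)(a)=\alpha(ba)$. For $\alpha,\beta\in\cP$
and $x\in G$ it follows that
\begin{equation}\label{eq:taux}
\tau_x(\alpha\shuffle\beta)=\tau_x\alpha\shuffle\tau_x\beta,\qquad
\tau_x(\alpha\succ\beta)=\tau_x\alpha\succ\tau_x\beta
+(\alpha\succ\beta)(x)\epsilon .
\end{equation}
For the second identity, evaluate separately on $\one$ and on words $av$ with
$v\in V$, using
$(\alpha\succ\beta)(av)=(\alpha\shuffle\beta(\cdot\,v))(a)$. In the same way,
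if $L$ is a Lie series and $D=\tau_L$, then
\begin{equation}\label{eq:tauL}
\begin{aligned}
D(\alpha\shuffle\beta)&=D\alpha\shuffle\beta+\alpha\shuffle D\beta,\\
D(\alpha\succ\beta)&=D\alpha\succ\beta+\alpha\succ D\beta
+(\alpha\succ\beta)(L)\epsilon .
\end{aligned}
\end{equation}
By truncation and (E), the identities \eqref{eq:tauL} remain true for
$\alpha\in\cE_r$ and $\beta\in\cP$ when $r<R(L)$. The \emph{invariant
polynomials}
\[
\cP_L=\{\varphi\in\cP:D\varphi=0\}
\]
form a subalgebra of $(\cP,\shuffle)$. They satisfy
$\varphi(e^{uL}x)=\varphi(x)$.

\subsection{Controlled paths}

We use Gubinelli's controlled paths \cite{Gub04,FH20}. The facts needed are
standard, but we prove them in the present notation. Fix a signature path $X$
satisfying \eqref{eq:decay}, and put $N=\lfloor p\rfloor$. Let $\cC$ be the
space of maps $t\mapsto y_t\in\pi^{(N)}\cP$ on $[0,1]$ such that
\[
\|y\|_\cC=\sup_t\|y_t\|+\max_{0\leqslant j\leqslant N}\ \sup_{s<t}
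\frac{\|\pi_j(y_t-\tau_{X_{s,t}}y_s)\|}{(t-s)^{(N+1-j)/p}}<\infty .
\]
The \emph{value} of $y$ is the $1/p$-H\"older function $y(t)=y_t(\one)$. We
say that $y=c$ on a set if $y_t=c\epsilon$ there. Complex controlled paths
are handled by linearity.

\begin{lem}\label{lem:controlled}
\begin{enumerate}
\item[(i)] The product $(yz)_t=\pi^{(N)}(y_t\shuffle z_t)$ is bounded and
makes $\cC$ a commutative unital algebra.
\item[(ii)] Let $y=(y^1,\dots,y^d)\in\cC^d$ and $u\in C^\infty(\R^d)$. Let
$T_b$ be the Taylor polynomial of $u$ of order $N$ at $b$, evaluated with
shuffle products. Then $u(y)_t=\pi^{(N)}T_{y(t)}(y_t)$ defines an element of
the closed unital subalgebra generated by $y^1,\dots,y^d$.
\item[(iii)] For $y,z\in\cC$, the limit over partitions
\[
\int_s^ty\,dz=\lim\sum_i(y_{t_i}\succ z_{t_i})(X_{t_i,t_{i+1}})
\]
exists, and $\int_s^t1\,dz=z(t)-z(s)$. The formula
$(\int y\,dz)_t=(\int_0^ty\,dz)\epsilon+\pi^{(N)}(y_t\succ z_t)$ defines a
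bounded bilinear map $\cC\times\cC\to\cC$.
\item[(iv)] The formula $\xi^X_t=\pi^{(N)}\tau_{X_t}\xi$ defines a bounded
map $\cE_r\to\cC+i\cC$ for every $r$. For $\alpha,\beta\in\cE$,
\[
\alpha^X(t)=\alpha(X_t),\qquad(\alpha\shuffle\beta)^X=\alpha^X\beta^X,\qquad
(\alpha\succ\beta)^X=\int\alpha^Xd\beta^X .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\tau=\tau_{X_{s,t}}$. For a bounded family $E_{s,t}$ of polynomials of
bounded degree, write $E\equiv0$ if
$\|\pi_jE_{s,t}\|\lesssim(t-s)^{(N+1-j)/p}$ for $j\leqslant N$. This relation
is preserved by $\tau$, and by $\shuffle$ and $\succ$ with bounded families
on either side. Components of degree above $N$ do not affect it. The
definition of $\cC$ reads $y_t\equiv\tau y_s$.

(i) By \eqref{eq:taux},
$\tau(yz)_s\equiv\tau y_s\shuffle\tau z_s\equiv(yz)_t$.

(ii) In the same way,
$\tau u(y)_s\equiv T_{y(s)}(\tau y_s)\equiv T_{y(s)}(y_t)$. Let $K$ be a
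closed ball containing all the values $y(t)$. Taylor's theorem gives
\[
T_{y(s)}(y_t)-T_{y(t)}(y_t)
=\sum_{|\nu|\leqslant N}c_\nu\,(y_t-y(t)\epsilon)^{\shuffle\nu},\qquad
|c_\nu|\lesssim\|u\|_{C^{N+1}(K)}(t-s)^{(N+1-|\nu|)/p}.
\]
The $\nu$-th term has no component of degree below $|\nu|$, so the sum is
$\equiv0$. Hence $\|u(y)\|_\cC\lesssim\|u\|_{C^{N+1}(K)}$. If $u$ is a
polynomial, $u(y)$ is that polynomial evaluated in the algebra $\cC$.
Polynomials are dense in $C^{N+1}(K)$, which proves the claim.

(iii) Put $\Xi_{s,t}=(y_s\succ z_s)(X_{s,t})$. For $s<t<t'$, \eqref{eq:taux}
gives
\[
\Xi_{s,t'}-\Xi_{s,t}-\Xi_{t,t'}
=(\tau y_s\succ\tau z_s-y_t\succ z_t)(X_{t,t'})
=O\big((t'-s)^{(N+1)/p}\big).
\]
Since $(N+1)/p>1$, the sewing lemma \cite[Lemma 4.2]{FH20} shows that the
limit exists and equals $\Xi_{s,t}+O((t-s)^{(N+1)/p})$, with constant
$O(\|y\|_\cC\|z\|_\cC)$. Together with \eqref{eq:taux}, this gives
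$\tau(\int y\,dz)_s\equiv(\int y\,dz)_t$. For $y=1$ one has
$\Xi_{s,t}=z_s(X_{s,t})-z(s)=z(t)-z(s)+O((t-s)^{(N+1)/p})$.

(iv) The functionals $\tau_{X_s}\xi$ are bounded in $\cE_r$, uniformly in
$s$, and $\tau_{X_t}=\tau\tau_{X_s}$. So the $j$-th component of
$\xi^X_t-\tau\xi_s^X$ is at most a constant times
$\|\xi\|_{\cE_r}\sum_{i>N-j}r^{i+j}\|\pi_iX_{s,t}\|$. By \eqref{eq:decay}
this has the required order. For polynomials, the product formula is
\eqref{eq:taux}. The same identity shows that $\Xi_{s,t}$ for
$(\alpha^X,\beta^X)$ equals
$(\alpha\succ\beta)(X_t)-(\alpha\succ\beta)(X_s)+O((t-s)^{(N+1)/p})$, and the
integral formula follows. The general case follows by truncation and (E).
\end{proof}

\section{The axis of a signature}\label{sec:axis}

In this section we reduce the problem to paths of the following kind.

\begin{defn}
A signature path $X$ on $[0,1]$ with $X_1=e^L\ne\one$ is \emph{transversal}
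if $X_t\in e^{\R L}X_s$ with $s<t$ holds only for $(s,t)=(0,1)$.
\end{defn}

\begin{prop}\label{prop:dichotomy}
For $g\in\Sp\setminus\{\one\}$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] The reduced path of $g$ is
$\Y\sqcup(e^{tl})_{0\leqslant t\leqslant1}\sqcup\overleftarrow{\Y}$ for a
possibly trivial path $\Y$ and a nonzero Lie polynomial $l$ of degree at most
$p$.
\item[(b)] One has $g=h^q$ for a unique indivisible $h\in\Sp$ and a unique
$q\geqslant1$, and $h$ is conjugate in $\Sp$ to the signature of a
transversal path.
\end{enumerate}
\end{prop}

The proof adapts the usual construction of an axis for a group acting on a
tree \cite{CM87}. It uses only Theorem \ref{thm:tree}, and no invariant
metric.

\begin{lem}\label{lem:locinj}
A locally injective $p$-path is injective.
\end{lem}

\begin{proof}
Otherwise, compactness provides $s<t$ with $Z_s=Z_t$ and $t-s$ minimal. The
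two halves of $Z|_{[s,t]}$ then give two different arcs between $Z_s$ and
$Z_{(s+t)/2}$. This contradicts Theorem \ref{thm:tree}.
\end{proof}

Let $k\in\Sp\setminus\{\one\}$. Extend its reduced path $X$ from $[0,1]$ to
$\R$ by $X_{t+1}=kX_t$. We call $k$ \emph{cyclically reduced} if this
extension is injective, and we then call $X(\R)$ its \emph{axis}. By
\eqref{eq:theta} with $L=\log k$, one has $\theta(X_{t+n})=\theta(X_t)+n$ for
$n\in\Z$. So the axis is closed and $X$ is a homeomorphism onto it.

\begin{lem}\label{lem:cyclic}
The reduced path of any $g\in\Sp\setminus\{\one\}$ has the form
$\Y\sqcup\X\sqcup\overleftarrow{\Y}$, where $\X$ is the reduced path of a
cyclically reduced element $k$.
\end{lem}

\begin{proof}
Let $Z:[0,1]\to\Sp$ be the reduced path of $g$. Let $s$ be the last time with
$gZ_s\in Z[0,1]$, and write $gZ_s=Z_{s'}$. By uniqueness of arcs,
$gZ_u=Z_{\phi(u)}$ for a decreasing homeomorphism $\phi:[0,s]\to[s',1]$.
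Since $g\neq\one$, the map $\phi$ has no fixed point. As $\phi(0)=1$, it
follows that $s'=\phi(s)>s$.

Put $\Y=Z|_{[0,s]}$, $a=Z_s$ and $k=a^{-1}Z_{s'}=a^{-1}ga$. The part
$Z|_{[s',1]}$ is a translate of $\overleftarrow\Y$. The periodic extension
$X$ of the reduced path of $k$ satisfies
\[
X[0,1]=a^{-1}Z[s,s'],\qquad X[-1,0]=a^{-1}g^{-1}Z[s,s'].
\]
By the choice of $s$, these sets meet only at $\one$. Thus $X$ is locally
injective, and Lemma \ref{lem:locinj} applies.
\end{proof}

\begin{lem}\label{lem:commute}
If $k$ is cyclically reduced and $b\in\Sp$ commutes with $k$, then
$bX(\R)=X(\R)$.
\end{lem}

\begin{proof}
Suppose first that $X(\R)$ and $bX(\R)$ are disjoint. Both are closed, so
some subarc $\beta$ of $[\one,b]$ runs from a point $X_s$ to a point $bX_t$
and has no other point on either set. The arc $k\beta$ has the same property
and runs from $X_{s+1}$ to $bX_{t+1}$. Follow $\beta$ backwards, then
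$X|_{[s,s+1]}$, then $k\beta$. This path is locally injective, so it is the
arc from $bX_t$ to $bX_{t+1}$. But that arc lies in $bX(\R)$ and cannot
contain $X_s$.

Hence $X_s=bX_t$ for some $s,t$, and then $X_{s+n}=bX_{t+n}$ for all
$n\in\Z$. Uniqueness of the arcs between these points finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
In case (a), $g$ has roots of all orders in $\Sp$, so none of its roots is
indivisible. The two cases are therefore exclusive. Take $k=e^L$ and $X$ from
Lemma \ref{lem:cyclic}. By Lemma \ref{lem:commute},
\[
\Gamma=\{u\in\R:e^{uL}\in\Sp\}=\{u\in\R:e^{uL}\in X(\R)\}.
\]
The first description shows that $\Gamma$ is a group containing $\Z$. The
second shows that it is closed.

Suppose that $\Gamma=\R$. Write $e^{uL}=X_{\rho(u)}$. Then $\rho$ is
continuous and injective and fixes the integers, so it is an increasing
homeomorphism. Thus $X_t=e^{\sigma(t)L}$ with $\sigma=\rho^{-1}$. In a
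parametrisation satisfying \eqref{eq:decay},
\[
|\sigma(t)-\sigma(s)|\,\|L_n\|=\|\pi_n\log X_{s,t}\|\leqslant C_n(t-s)^{n/p}.
\]
Since $\sigma$ is not constant, $L_n=0$ for all $n>p$. This is case (a).

Otherwise $\Gamma=q^{-1}\Z$ for an integer $q\geqslant1$. The only possible
$j$-th root of $k$ in $G$ is $e^{L/j}$. So $h_0=e^{L/q}$ is the only
indivisible root of $k$ in $\Sp$. Write $h_0X_t=X_{\rho(t)}$. The
homeomorphism $\rho$ of $\R$ has no fixed point and satisfies
$\rho^q(t)=t+1$. Hence it is increasing and $\rho(t)>t$ for all $t$. Put
$T=\rho(0)$, so that $X_T=h_0$.

Suppose that $0\leqslant s<t\leqslant T$ and $X_t=e^{uL}X_s$. Then
$u\in\Gamma$, so $t=\rho^j(s)$ for some $j\geqslant1$. This gives
$t\geqslant\rho(s)\geqslant T$, and hence $(s,t)=(0,T)$. So $X|_{[0,T]}$ is
transversal after rescaling time. Conjugating back to $g$ gives case (b).
\end{proof}

\section{Resonant integral identities}\label{sec:res}

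Here $X$ is any signature path satisfying \eqref{eq:decay}, with endpoint
$g=e^L$. The next theorem requires only that the radius of $L$ exceed the
scale at which the resonance occurs.

\begin{thm}\label{thm:res}
Let $r<R(L)$. Suppose that $\xi,\eta\in\cE_r$ satisfy
\begin{equation}\label{eq:eigen}
\xi(La)=\lambda\xi(a),\qquad\eta(aL)=\mu\eta(a)\qquad(a\in A_r),
\end{equation}
where $\lambda\neq\mu$ and $e^\lambda=e^\mu$. Then
\[
\int_0^1(\xi\shuffle\eta^\dagger)^X\,\varphi^X\,d\psi^X=0
\qquad\text{for all }\varphi,\psi\in\cP_L .
\]
\end{thm}

\begin{rem}
The integrand has value $\xi(X_t)\eta(X_t^{-1})\varphi(X_t)$. For a planar
path $(x_t,y_t)$ from $(0,0)$ to $(1,0)$, one can take
$\xi(X_t)=e^{2k\pi ix_t}$, $\eta=\varphi=\epsilon$ and $\psi(X_t)=y_t$. This
gives the identity $\int e^{2k\pi ix_t}dy_t=0$ of \cite[Theorem 3.1]{BGW25}.
\end{rem}

The following lemma is an algebraic form of the identity
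$(\zeta*\eta)(g)=\int_0^1\eta(X_{t,1})\,d\zeta(X_t)$.

\begin{lem}\label{lem:concat}
Let $\zeta,\eta\in\cE$ with $\zeta(\one)=0$, and put
$\eta_b(a)=\eta(a^\dagger b)$. Then $(\zeta*\eta)(g)=(\eta_g\succ\zeta)(g)$.
\end{lem}

\begin{proof}
Since $g$ belongs to every $A_r$, truncation and (E) reduce the claim to
polynomial $\zeta,\eta$. In each bidegree, the functional
$B(a\boxtimes b)=(\eta_b\succ\zeta)(a)$ is a finite signed sum of
permutations of functionals $\zeta_i\otimes\eta_j$, so it is bounded. For a
word $w=v_1\cdots v_n$,
\[
B(\Delta w)=\sum\zeta(v_I)\,\eta(v_J^\dagger v_K).
\]
The sum is over partitions of $\{1,\dots,n\}$ into $I,J,K$ such that
$I\neq\emptyset$ and every element of $J$ is less than $\max I$.

Fix $I$ and put $k=\max I$ and $M=\{1,\dots,k\}\setminus I$. The sum over $J$
equals
\[
\zeta(v_I)\,\eta\Big(\sum_{J\subseteq M}v_J^\dagger v_{M\setminus J}\;
v_{k+1}\cdots v_n\Big).
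\]
If $M\neq\emptyset$, the terms cancel in pairs on moving $\min M$ into or out
of $J$. Only the sets $I=\{1,\dots,k\}$ remain, so $B\circ\Delta=\zeta*\eta$.
Now evaluate at $g$ and use $\Delta g=g\boxtimes g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Choose $r<r'<r''<R(L)$ and put $\zeta=(\xi\shuffle\varphi)\succ\psi$. By (E),
$\zeta\in\cE_{r'}$ and $\zeta*\eta\in\cE_{r''}$. Since $D\xi=\lambda\xi$ and
$D\varphi=D\psi=0$, the identities \eqref{eq:tauL} give
\begin{equation}\label{eq:zeta}
D\zeta=\lambda\zeta+\zeta(L)\epsilon,\qquad\zeta(\one)=0 .
\end{equation}
For $a,b\in A_{r''}$ one has
\[
(\zeta*\eta)(ab)=\big(\zeta*\eta(\cdot\,b)\big)(a)
+(\tau_a\zeta*\eta)(b)-\zeta(a)\eta(b).
\]
For words, this says that a cut of $ab$ falls in $a$ or in $b$, the cut
between them being counted twice. The general case follows from (E) by
density.

Take $a=L$ and $b=L^n$, and write $c_n=(\zeta*\eta)(L^n)$. By
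\eqref{eq:eigen} and \eqref{eq:zeta},
\[
c_{n+1}=\mu^nc_1+\lambda c_n,\qquad c_0=0 .
\]
Hence $c_n=c_1(\lambda^n-\mu^n)/(\lambda-\mu)$. The exponential series of $L$
converges in $A_{r''}$, so
\[
(\zeta*\eta)(g)=c_1\,\frac{e^\lambda-e^\mu}{\lambda-\mu}=0 .
\]
On the other hand, \eqref{eq:eigen} gives $\eta_g=e^\mu\eta^\dagger$. By
Lemma \ref{lem:concat}, \eqref{eq:zinbiel} and Lemma
\ref{lem:controlled}(iv),
\[
(\zeta*\eta)(g)
=e^\mu\big((\eta^\dagger\shuffle\xi\shuffle\varphi)\succ\psi\big)(g)
=e^\mu\int_0^1(\xi\shuffle\eta^\dagger)^X\varphi^Xd\psi^X .\qedhere
\]
\end{proof}

\section{A non-vanishing theorem for transversal paths}\label{sec:nonvan}

Let $X$ be a transversal path satisfying \eqref{eq:decay}, with $X_1=e^L$.
Let $\cC_0$ and $\cC_1$ be the closures in $\cC$ of
$\{\varphi^X:\varphi\in\cP_L\}$ and $\{\varphi^X:\varphi\in\cP\}$
respectively. Both are closed unital subalgebras. By Lemma
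\ref{lem:controlled}(ii), both are stable under smooth functions.

\begin{thm}\label{thm:nonvan}
If $f\in\cC_1$ satisfies $\int_0^1f\varphi^Xd\psi^X=0$ for all
$\varphi,\psi\in\cP_L$, then $f(0)=0$.
\end{thm}

For a BV path one could argue by uniform approximation. A rough integral also
depends on the higher components of the integrand, so we need approximation
in $\cC$. We obtain it by showing that, on a proper subinterval, the
coordinate $\theta=\theta_L$ along the cosets is itself a limit of invariant
polynomials.

\subsection{Invariant polynomials and winding forms}

\begin{lem}\label{lem:slice}
The algebra $(\cP,\shuffle)$ is generated by $\cP_L$ and $\theta$. If $s<t$
and $(s,t)\neq(0,1)$, then $\varphi(X_s)\neq\varphi(X_t)$ for some
$\varphi\in\cP_L$.
\end{lem}

\begin{proof}
This is the standard slice construction for a locally nilpotent derivation.
The derivation $D$ lowers degrees and satisfies $D\theta=\epsilon$. With all
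products taken as shuffles, put
\[
\varphi^\natural=\sum_{j\geqslant0}\frac{(-\theta)^j\,D^j\varphi}{j!}
\qquad(\varphi\in\cP).
\]
The sum is finite, and $D\varphi^\natural=0$ by telescoping. The binomial
theorem gives $\varphi=\sum_j\theta^j(D^j\varphi)^\natural/j!$, which proves
the first claim.

For $x\in G$ one has $\varphi^\natural(x)=\varphi(e^{-\theta(x)L}x)$.
Polynomials separate the points of $G$. So if all invariant polynomials agree
at $X_s$ and $X_t$, then $X_t\in e^{\R L}X_s$. Transversality gives the
second claim.
\end{proof}

\begin{lem}\label{lem:wind}
For $0<a<b<1$ there are $\chi,\kappa\in\cC_0$ such that $\chi=0$ outside
$(a,b)$ and $\int_0^1\chi\,d\kappa=1$.
\end{lem}

\begin{proof}
Let $K,K'\subseteq[0,1]$ be compact sets with disjoint images in $\R/\Z$. By
Lemma \ref{lem:slice} and compactness of $K\times K'$, there are
$\varphi_1,\dots,\varphi_d\in\cP_L$ such that $t\mapsto(\varphi_i(X_t))_i$
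maps $K$ and $K'$ to disjoint compact subsets of $\R^d$. Choose a smooth $u$
equal to $1$ near the first and to $0$ near the second. Then
$u(\varphi_1^X,\dots,\varphi_d^X)\in\cC_0$ equals $1$ on $K$ and $0$ on $K'$.

Fix $a<a'<b'<b$. By the above, there are $\chi,\kappa\in\cC_0$ with
\begin{align*}
\chi&=1\text{ on }[a',b'],&\chi&=0\text{ on }[0,a]\cup[b,1],\\
\kappa&=1\text{ on }[b',b],&\kappa&=0\text{ on }[a,a'].
\end{align*}
For $t\notin(a',b')$, either $\chi_t=0$ or $\kappa_t\in\R\epsilon$, so
$\chi_t\succ\kappa_t=0$. Therefore
\[
\int_0^1\chi\,d\kappa=\int_{a'}^{b'}1\,d\kappa=\kappa(b')-\kappa(a')=1.
\qedhere
\]
\end{proof}

\subsection{Local approximation}

\begin{lem}\label{lem:approx}
If $\chi\in\cC_0$ vanishes on $[1/2,1]$, then $y\chi\in\cC_0$ for every
$y\in\cC_1$.
\end{lem}

\begin{proof}
Let $\varphi,\psi\in\cP_L$ and $\zeta=\varphi\succ\psi$. By \eqref{eq:tauL},
$D\zeta=\zeta(L)\epsilon$. Thus $\zeta-\zeta(L)\theta\in\cP_L$, and
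\[
\zeta(X_1)=\sum_{n\geqslant0}\frac{(D^n\zeta)(\one)}{n!}=\zeta(L).
\]
By Lemma \ref{lem:controlled}(iv), this shows that
\begin{equation}\label{eq:primitive}
\int z\,dz'-\Big(\int_0^1z\,dz'\Big)\theta^X\in\cC_0
\end{equation}
for $z=\varphi^X$ and $z'=\psi^X$. By continuity, \eqref{eq:primitive} holds
for all $z,z'\in\cC_0$.

Take for $(z,z')$ the pair given by Lemma \ref{lem:wind} for the interval
$(1/2,3/4)$. Then $\theta^X-\int z\,dz'$ belongs to $\cC_0$ and coincides
with $\theta^X$ on $[0,1/2]$. By Lemma \ref{lem:slice}, every $\varphi^X$
with $\varphi\in\cP$ therefore coincides on $[0,1/2]$ with an element of
$\cC_0$. Hence $\varphi^X\chi\in\cC_0$. The lemma follows by taking limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvan}]
By continuity, $\int_0^1fz\,dz'=0$ for all $z,z'\in\cC_0$. Suppose that
$f(0)\neq0$. Choose $b\in(0,1/2)$ such that the value of $f$ has no zero on
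$[0,b]$. Choose $u\in C^\infty(\R)$ with $u(x)=1/x$ near $f([0,b])$. Then
$u(f)\in\cC_1$, and $f\,u(f)=1$ on $[0,b]$ as a controlled path.

Take $\chi,\kappa$ from Lemma \ref{lem:wind} for the interval $(b/2,b)$. By
Lemma \ref{lem:approx}, $u(f)\chi\in\cC_0$. Hence
\[
0=\int_0^1f\,u(f)\chi\,d\kappa=\int_0^1\chi\,d\kappa=1,
\]
a contradiction.
\end{proof}

\section{The radius of convergence}\label{sec:radius}

We now combine the last three sections. Write $\sigma_r(a)$ for the spectrum
of $a$ in $A_r$.

\begin{thm}\label{thm:spec}
Let $h\in\Sp$ be indivisible, let $L=\log h$ and let $r>0$.
\begin{enumerate}
\item[(i)] If $r<R(L)$, then $\sigma_r(h)\cap(-\infty,0]=\emptyset$.
\item[(ii)] If $\sigma_r(h)\cap(-\infty,0]=\emptyset$, then $L\in A_r$ and
$\sigma_r(L)\subseteq\{z:|\mathrm{Im}\,z|<\pi\}$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The statement is invariant under conjugation in $\Sp$. By Proposition
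\ref{prop:dichotomy}, we may assume that $h$ is the endpoint of a transversal
path $X$ satisfying \eqref{eq:decay}. Suppose that the claim fails. By the
spectral mapping theorem, $e^\lambda<0$ for some $\lambda\in\sigma_r(L)$.
Since $L$ is real, $\mu=\bar\lambda$ also lies in $\sigma_r(L)$. Moreover,
$\mu\neq\lambda$ and $e^\mu=e^\lambda$.

As $\lambda\neq0$, the element $L-\lambda$ is invertible as a formal series.
A one-sided inverse in $A_r$ would equal the formal inverse and so would be
two-sided. Hence $(L-\lambda)A_r$ is a proper right ideal, and its closure
does not contain $\one$. The same holds for the left ideal $A_r(L-\mu)$. The
Hahn--Banach theorem gives $\xi,\eta\in\cE_r$ satisfying \eqref{eq:eigen}
with $\xi(\one)=\eta(\one)=1$.

Put $f=\mathrm{Re}\,(\xi\shuffle\eta^\dagger)^X$. By truncation and Lemma
\ref{lem:controlled}(iv), $f\in\cC_1$, and $f(0)=1$. Theorem \ref{thm:res}
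gives $\int_0^1f\varphi^Xd\psi^X=0$ for all $\varphi,\psi\in\cP_L$. This
contradicts Theorem \ref{thm:nonvan}.

(ii) The holomorphic functional calculus gives a principal logarithm of $h$
in $A_r$, with spectrum in the stated strip. Its constant term is zero,
because $\epsilon$ is a character and $\epsilon(h)=1$. The formal exponential
is injective on series with zero constant term, so this logarithm is $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:radius}}

By Proposition \ref{prop:dichotomy}, $g=h^q$ with $h$ indivisible, and $h$
and $q$ are unique. Since $\log g=qL$, we have $R(\log g)=R(L)$.

\medskip\noindent\emph{The formula.} Put $\varrho=\inf_{c>0}R((c+h)^{-1})$.
If $r<R(L)$, then Theorem \ref{thm:spec}(i) gives $(c+h)^{-1}\in A_r$ for all
$c>0$, so $\varrho\geqslant r$. If $r<\varrho$, then $c+h$ is invertible in
$A_r$ for all $c>0$, and so is $h$. Theorem \ref{thm:spec}(ii) then gives
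$R(L)\geqslant r$. Thus $R(L)=\varrho$.

\medskip\noindent\emph{The bound for $m=1$.} Put $r=\pi/\|L_1\|$. Since
$\|\theta\|=1/\|L_1\|$, the formula
$a\mapsto\sum_n(i\pi)^n\theta^{\otimes n}(a_n)$ defines a character of $A_r$.
It annihilates Lie elements of degree at least two, so it sends $h$ to
$e^{i\pi}=-1$. Hence $-1\in\sigma_r(h)$, and Theorem \ref{thm:spec}(i) gives
$R(L)\leqslant r$.

\medskip\noindent\emph{The bound for general $m$.} Let $r<R(L)$. By Theorem
\ref{thm:spec}, $\sigma_r(L)$ lies in the strip $|\mathrm{Im}\,z|<\pi$. The
function $\tanh(z/4)$ maps this strip into the open unit disc. So
$w=\tanh(L/4)\in A_r$ has spectral radius less than one. The lowest component
of $w^k$ is $(L_m/4)^{\otimes k}$, whence
\[
\|w^k\|_r\geqslant\big(r^m\|L_m\|/4\big)^k .
\]
Taking $k$-th roots gives $r^m\|L_m\|<4$. This proves \eqref{eq:bounds}.

\medskip\noindent\emph{Optimality.} This is the case $m=1$ of the next
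example. \qed

\begin{example}\label{ex:sharp}
Let $l,l'$ be linearly independent homogeneous Lie polynomials with
$m=\deg l\leqslant\deg l'\leqslant p$. Put $h_\delta=e^le^{\delta l'}$ for
$\delta>0$. The periodic extension of this two-segment path is locally
injective, so $h_\delta$ is cyclically reduced.

By Lemma \ref{lem:commute}, a root of $h_\delta$ maps the axis to itself. It
has no fixed point, so it preserves the orientation. It also preserves the
directions of the segments. It therefore sends the corner $\one$ to a corner
of the same type, that is, to an integer power of $h_\delta$. Hence
$h_\delta$ is indivisible.

If $r^m\|l\|<\pi$, then $\sigma_r(e^l)$ avoids $(-\infty,0]$. Since
$h_\delta\to e^l$ in $A_r$ as $\delta\to0$, the same is true of
$\sigma_r(h_\delta)$ for small $\delta$. Theorem \ref{thm:spec}(ii) now gives
\[
\liminf_{\delta\to0}\;R(\log h_\delta)^m\,\|\pi_m(\log h_\delta)\|
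\geqslant\pi .
\]
So no constant smaller than $\pi$ is possible in \eqref{eq:bounds}. For
$m=1$, the path consists of two line segments.
\end{example}

\subsection{Proof of Theorem \ref{thm:class}}

If \eqref{eq:pure} holds, then $\log S(\X)=ala^{-1}$ has infinite R.O.C.\ by
\eqref{eq:conj}. Conversely, suppose that $g=S(\X)$ satisfies
$R(\log g)=\infty$. If $g=\one$, take $l=0$; a tree-reduced $\X$ is then
constant. Otherwise, the bound \eqref{eq:bounds} rules out case (b) of
Proposition \ref{prop:dichotomy}. Case (a) gives both \eqref{eq:pure} and the
stated form of the reduced path. \qed

\begin{rem}\label{rem:dev}
For the projective norm, a linear map $F$ from $V$ into a Banach algebra
extends to a bounded homomorphism $\hat F$ on $A_r$ whenever
$\|F\|\leqslant r$. The inclusion $V\to A_r$ is one such map. By Theorem
\ref{thm:spec}, for indivisible $h$ the radius $R(\log h)$ is thus the
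infimum of $\|F\|$ over all developments for which $\hat F(h)$ has a negative
spectral value. Negative spectrum, the source of the obstruction in
\cite{LS06}, therefore accounts for the radius completely.
\end{rem}

\begin{rem}
The Magnus expansion in a Banach algebra converges when the driving path has
length less than $2$ \cite{MO01,Lak17}. Hence a non-closed BV path with
indivisible signature satisfies
\[
\frac{2}{\mathrm{length}(\gamma)}\leqslant R(\log S(\gamma))
\leqslant\frac{\pi}{\|\gamma_1-\gamma_0\|}.
\]
\end{rem}

\section{Infinite radius over all time intervals}\label{sec:local}

We finish with the extension of \cite[Theorem 4.1]{BGW25} to rough paths. As
in the BV case, the time change need not be monotone.

\begin{thm}\label{thm:local}
Let $\X$ be a weakly geometric $p$-rough path over $V$. Then
$R(\log X_{s,t})=\infty$ for all $s<t$ if and only if $X_t=e^{\sigma(t)l}$
for a continuous real function $\sigma$ and a Lie polynomial $l$ of degree at
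most $p$.
\end{thm}

\begin{proof}
The condition is clearly sufficient. For necessity, let $K=X[0,1]$, and
assume $K\neq\{\one\}$. For distinct $x,y\in K$, Theorem \ref{thm:tree} gives
$[x,y]\subseteq K$, and by hypothesis $R(\log(x^{-1}y))=\infty$.

Call an arc \emph{straight with direction $l$} if it lies in a coset
$xe^{\R l}$, where $l\neq0$ is a Lie polynomial of degree at most $p$. Two
such cosets with two common points coincide, and their directions are
proportional. By Theorem \ref{thm:class}, every arc in $K$ is a translate of
a path $\Y\sqcup\beta\sqcup\overleftarrow\Y$, where $\beta$ is a straight arc
and $\Y$ may be trivial. Whether or not $\Y$ is trivial, this implies:

\begin{quote}
$(\ast)$ An arc in $K$ which ends with a straight piece of direction $l$ also
begins with a straight piece of direction $l$.
\end{quote}

Let $Z:[0,1]\to K$ be an arc. It contains a straight piece $Z|_{[a,b]}$, with
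direction $l$ say. For each $t<b$, apply $(\ast)$ to $Z|_{[t,b]}$. It shows
that $Z$ stays in $Z_te^{\R l}$ for a short time after $t$. Since the cosets
are closed, $Z[0,b]$ lies in a single coset. The same argument for the
reversed arc shows that $Z[a,1]$ lies in that coset too. So every arc in $K$
is straight.

Now let $x,y\in K\setminus\{\one\}$. Suppose that the directions of
$[\one,x]$ and $[\one,y]$ are not proportional. These arcs then meet only at
$\one$, so their union is $[x,y]$. But this union is not straight, which is a
contradiction. Hence $K\subseteq e^{\R l}$ for a single $l$. By
\eqref{eq:theta}, $X_t=e^{\sigma(t)l}$ with the continuous function
$\sigma(t)=\theta_l(X_t)$.
\end{proof}

\end{document}
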